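# Steiner Point Removal with Distortion $O(\log k/\log\log k)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every edge-weighted graph with $k$ terminals has a minor on the terminals that preserves all terminal distances within a factor $O(\log k/\log\log k)$. This improves Filtser's $O(\log k)$ bound and shows that the optimal distortion for Steiner point removal is sublogarithmic.

## 1. Introduction

Let $G$ be a connected graph with positive edge lengths, shortest-path metric $d$, and a set $T$ of $k$ terminals. A *terminal minor* is a minor $H$ of $G$ with vertex set $T$ in which each edge $tt'$ has length $d(t,t')$. Thus $d_H\ge d$. Its *distortion* is $\max_{t\ne t'}d_H(t,t')/d(t,t')$. The Steiner point removal problem asks for a terminal minor of small distortion.

**Previous results.** For trees the optimal distortion is $8$ [Gup01, CXKR06], and for graphs excluding a fixed minor it is $O(1)$ [CCL+24]. For general graphs, Kamma, Krauthgamer and Nguyen [KKN15] proved $O(\log^5k)$. Cheung [Che18] improved this to $O(\log^2k)$, and Filtser [Fil18, Fil19] to $O(\log k)$, the best bound previously known.

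Chen and Tan [CT24] proved a lower bound of $\Omega(\sqrt{\log k/\log\log k})$. Chandrasekaran, Chekuri, Chen and Zhu [CCCZ26] recently improved it to $\Omega(\sqrt{\log k})$.

**Theorem 1.** *Every connected edge-weighted graph with $k$ terminals has a terminal minor of distortion $O(\log k/\log\log k)$.*

This is an existence theorem. We make no claim about running time and do not optimize constants.

**Method.** Earlier proofs bound the cost of following a shortest path through the minor, and take a union bound over $\mathrm{poly}(k)$ paths. We allow detours instead. Let $h=\Theta(\log k/\log\log k)$. While growing the branch sets, we give each vertex a *label*, which is another vertex that it can reach cheaply in the minor. When two labels come close, we protect a single *witness* path between them, and reroute other paths between these labels through it. Only $e^{O(h)}$ witnesses lie near any point. The local lemma then lets us cut each witness only $O(h)$ times.

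Several ingredients have known antecedents:

- The reduction to $\mathrm{poly}(k)$ vertices is used as in [Che18].
- Spreading volume growth over $\log\log k$ scales comes from 0-extension [FHRT03].
- Labels and witnesses are modelled on superclustering and interconnection in spanners [EP04, BP20].
- The growth steps are randomly shifted Voronoi partitions in the style of [MPX13].
- Lemma 3 adapts the shattering method of Beck and Alon [Bec91, Alo91].

We use two published tools.

**Exact minors** [KNZ14, Theorem 2.1]. $G$ has a weighted minor that contains $T$, has $O(k^4)$ vertices, and preserves terminal distances exactly.

**Local lemma** (Erdős–Lovász; see [HSS11, Theorems 1.1 and 2.1]). Consider finitely many events determined by independent variables, and let $0<x<1$. Suppose each event shares variables with at most $q$ others and has probability at most $x(1-x)^q$. Then with positive probability none occurs. Moreover, if a function $g\ge0$ shares variables with at most $q'$ of the events, then
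$$\mathbb E[g\mid\text{none occurs}]\le(1-x)^{-q'}\,\mathbb Eg .$$
The cited bound is for events. Apply it to $\{g>t\}$ and integrate over $t$.

## 2. Two probabilistic lemmas

**Lemma 2.** *Let $(E_u)_{u\in A}$ be finitely many independent exponential variables of mean $1$. Let $c_{uj}\ge0$ for $u\in A$ and $1\le j\le N$, with some $c_{uj}>0$ for each $j$. Put*
$$t_j=\min_u E_u/c_{uj},\qquad L_u=\max_j t_jc_{uj},\qquad M=|\{u:E_u\le\tfrac54L_u\}|.$$
*Then $\mathbb E\,2^M\le3^N$.*

*Proof.* Always $L_u\le E_u$. The set $W=\{u:L_u=E_u\}$ consists of the indices attaining one of the minima, so $|W|\le N$ almost surely.

Fix $B\subseteq A$. For $x\in(0,\infty)^B$, define $t_j(x)$ and $L_u(x)$, $u\in A$, as above but with the minima taken over $B$. Let $\Omega$ be the cone of those $x$ for which all $t_j(x)$ are finite and $L_u(x)=x_u$ for all $u\in B$. The function $\sigma(x)=\sum_{u\in A}L_u(x)$ is homogeneous of degree one.

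We have $W=B$ exactly when $x=(E_u)_{u\in B}$ lies in $\Omega$ and $E_u>L_u(x)$ for all $u\notin B$. Hence $\Pr[W=B]=\int_\Omega e^{-\sigma}$. Given $W=B$ and $x$, memorylessness shows that the indices $u\notin B$ are counted in $M$ independently, with probabilities at most $L_u/4$. Therefore
$$\mathbb E\big[2^M\mathbf 1_{W=B}\big]\le2^{|B|}\int_\Omega e^{-3\sigma/4}=(8/3)^{|B|}\Pr[W=B].$$
Sum over all $B$ with $|B|\le N$. ∎

The next lemma is a local lemma for several adaptive rounds. Let $\Delta\ge16$ be an integer. Let $\Gamma$ be a fixed graph of maximum degree less than $\Delta$ on at most $e^\Delta$ vertices, called *old items*.

In each of at most $n$ rounds, an adversary who knows the past presents finitely many independent random variables and a finite set of *items* that includes the old ones. Each item $w$ has a set of variables and a function $Z_w\ge0$ of them with $\mathbb EZ_w\le1$. Two items *overlap* if they are equal or share a variable. We require that:

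1. each item overlaps at most $\Delta$ items;
2. the old items overlapping any one item are pairwise adjacent in $\Gamma$.

We then choose the values of that round's variables.

**Lemma 3.** *We can choose the values so that $Z_w\le\Delta^4$ for every item in every round, and so that, at all times, the product of the values taken so far by $Z_w$ is at most $32^n\Delta^{10}$ for every old item $w$.*

*Proof.* For an old item $w$, let its weight $W_w$ be the product of the values of $1+Z_w$ so far. Call $w$ *heavy* if $W_w\ge\theta:=8^n\Delta^3$. A *block* is a component of the subgraph of $\Gamma$ induced by the heavy items.

A *test set* is a set of $\Delta$ old items that is independent in $\Gamma$ and connected in the square $\Gamma^2$. By the standard count of connected sets, there are at most $e^\Delta(e\Delta^2)^\Delta<\Delta^{3\Delta}$ test sets. Every block with at least $\Delta^2$ items contains one: start with any item of the block, and repeatedly add an item of the block at distance exactly $2$ from those chosen.

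Let $\Phi=\sum_I\prod_{w\in I}W_w$, summed over all test sets. In each round we shall ensure that:

- (a) $Z_w\le\Delta^4$ for every item;
- (b) the total weight of each current block grows by a factor at most $4$;
- (c) $\Phi$ grows by a factor at most $8^\Delta$.

By (c), $\Phi<\theta^\Delta$ throughout. So no test set is entirely heavy, and every block has fewer than $\Delta^2$ items.

Consider a round. By condition 2, each item overlaps items of at most one block, and distinct blocks use disjoint variables. For each block, (b) has probability at least $1/2$ by Markov's inequality. Condition the variables of each block on this event and regard them as a single variable. This gives a product measure $\mu$. For any function $g\ge0$ of the variables of $j$ items, $\mathbb E_\mu g\le2^j\,\mathbb Eg$.

Under $\mu$, each event $\{Z_w>\Delta^4\}$ has probability at most $2\Delta^{-4}$. It shares variables with at most $q=2\Delta^3$ such events, including itself. With $x=4\Delta^{-4}$ we have $(1-x)^q\ge1/2$, so the local lemma applies. The items of a test set $I$ have disjoint original variables, by condition 2. Hence
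$$\mathbb E_\mu\Big[\prod_{w\in I}(1+Z_w)\ \Big|\ \text{(a)}\Big]\le2^\Delta\cdot2^\Delta\cdot\prod_{w\in I}\mathbb E(1+Z_w)\le8^\Delta .$$
Thus some outcome satisfies (a), (b) and (c).

After a round, each block is a union of previous blocks and newly heavy items. By (a), a newly heavy item has weight at most $2\Delta^4\theta$. By (b) and induction, the average weight in a block after $t$ rounds is at most $4^t\cdot2\Delta^4\theta$. So every weight is at most $\Delta^2\cdot4^n\cdot2\Delta^4\theta\le32^n\Delta^{10}$. ∎

## 3. The construction

Throughout, $k$ is sufficiently large and all implied constants are absolute. Bounded $k$ is covered by [Fil18].

### Setup

By [KNZ14] we may assume that $G$ has $m\le k^9$ edges. Scale so that these *original edges* have length at least $3$, and subdivide them into edges of length at most $\varepsilon=10^{-4}$.

Let $D(v)=d(v,T)$. Give each nonterminal $v$ a *parent*, namely the next vertex on a shortest path from $v$ to $T$. We call $v$ a *child* of its parent.

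We gradually assign vertices $v$ to terminals $f(v)$. Assigned vertices are *covered*, and $f^{-1}(t)$ is the *cell* of $t$. A path is *uncovered* if all its vertices are. Each cell will always be connected and contain its terminal. Initially, each vertex with $D\le1$ is assigned to its nearest terminal. These initial cells are pairwise nonadjacent.

By connectivity of the cells, the uncovered vertices on an original edge always form one interval. For the same reason, contracting the final cells gives a terminal minor $H$ of the unsubdivided graph. We abbreviate $d_H(f(u),f(v))$ to $d_H(u,v)$.

For a path $P$, let $|P|$ be its length and $D(P)=\min_{v\in P}D(v)$. Call $P$ *short* if $|P|\le D(P)/200$. Subpaths of short paths are short, and $D\le1.005\,D(P)$ on a short path $P$.

A path $P$ with $D(P)>1$ can be cut greedily into short paths $P_1,\dots,P_q$, with consecutive ones sharing an end. Then, for any $x\in P$,
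$$|P_j|\ge D(P_j)/400\quad(j<q),\qquad\sum_jD(P_j)\le401|P|+D(x).\tag{1}$$

Fix
$$\Lambda=2^{30},\qquad K=\Big\lfloor\frac{\ln\ln k}{10\ln\Lambda}\Big\rfloor,\qquad h=\frac{10\ln k}{K},\qquad b_i=\Lambda^{i(K+1)}.$$
Then $h=O(\log k/\log\log k)$ and $\Lambda^{5K}\le h$.

### Epochs and roots

We run *epochs* $i=0,1,\dots$ until all vertices are covered. At the start of epoch $i$, all vertices with $D\le b_i$ are covered; Lemma 5 maintains this. Let $U_i$ be the uncovered set at that time. Let $d_i$ be the distance in $G[U_i]$, which may be infinite.

Within epoch $i$, put $R_j=\Lambda^{j+1}b_{i+1}$. Let $X_0$ be a maximal subset of $\{v\in U_i:D(v)\le b_{i+1}\}$ whose pairwise $d_i$-distances exceed $b_{i+1}$. Its elements are the *roots*.

A root on an original edge is within $b_{i+1}$ of an end of that edge, measured along the edge. Since the uncovered vertices of the edge form an interval, the edge carries at most two roots. Thus $|X_0|\le2m$.

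Call $x\in X_j$ *$j$-crowded* if more than $e^h$ points of $X_j$ are within $d_i$-distance $10^5R_j$ of $x$. Let $X_{j+1}$ be a maximal set of $j$-crowded points whose pairwise $d_i$-distances exceed $2\cdot10^5R_j$. Then $|X_{j+1}|\le e^{-h}|X_j|$, so $X_K=\emptyset$. The roots in $X_j\setminus X_{j+1}$ have *rank* $j$.

### Passes

The epoch consists of *passes* with decreasing indices
$$\tau=R_{K-1},\ R_{K-1}-b_i,\ \dots,\ 2b_i,\ b_i.$$
The *scale* $S$ of pass $\tau$ is the largest power of two dividing $\tau$. A root of rank $j$ is *awake* in the passes with $\tau\le R_j$. Every vertex covered during the epoch receives a root as its *label*.

A pass consists of a planting step, followed by growth steps at *levels* $a=2b_i,4b_i,8b_i,\dots,4S$. An epoch has $\Lambda^{2K+1}$ passes and at most $\Lambda^{5K}\le h$ growth steps.

**Planting step.** An uncovered vertex $x$ is *active* if $S/4<D(x)\le S$ and either $x$ is an awake root or $x$ has a neighbour covered earlier in this epoch. Its *stem* is the path that follows parents from $x$ and stops just before the first covered vertex.

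Choose a maximal set of active vertices such that no uncovered short path meets the stems of two of them. In particular, the chosen stems are disjoint. Add each chosen stem to the cell of the covered vertex at which it stopped. Label the stem of $x$ with $x$ if $x$ is an awake root. Otherwise give it the label of a neighbour of $x$ covered earlier in this epoch.

**Growth step at level $a$.** The *sources* are the vertices covered so far in this pass that satisfy $a/16<D\le a$. Put $\varphi=\min(D,2a)$. For a source $u$ and an uncovered vertex $v$, let $P_{uv}$ be a shortest $u$–$v$ path whose vertices other than $u$ are uncovered. Set
$$\rho(u,v)=|P_{uv}|+D(u)-\varphi(v),$$
or $\rho(u,v)=\infty$ if there is no such path.

Each source has a radius $r_u\in[a/100,\,3a/100]$, chosen in Section 5. Its *score* at $v$ is $r_u-\rho(u,v)$. If the largest score at $v$ is nonnegative, then the source attaining it *captures* $v$, with ties broken by a fixed order. The vertex $v$ joins that source's cell and takes its label. All captures are simultaneous.

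If $v,v'$ are joined by an uncovered path of length $\ell$, then
$$\rho(u,v')\le\rho(u,v)+\big(\ell+\varphi(v)-\varphi(v')\big).\tag{2}$$
The added term lies in $[0,2\ell]$ and does not depend on $u$. It is zero on the edge from a parent to a child $v'$ with $D(v')\le2a$. Equality holds in (2) along $P_{uv'}$. So a source that captures $v'$ captures all uncovered vertices of $P_{uv'}$, and the cells remain connected.

Say that $u$ *reaches* $v$ if $\rho(u,v)\le3a/100$. This is necessary for capture. It implies that every $z\in P_{uv}$ satisfies $D(z)\le2a+\rho(u,v)$ and $2(D(u)-D(z))\le\rho(u,v)$. Consequently, if $u$ reaches $v$, then
$$|P_{uv}|<2.1a,\quad\text{and}\quad a/25<D<3a\ \text{ on $P_{uv}$ and on every short path through $v$.}\tag{3}$$
In particular, a pass of scale $S$ covers only vertices with $D<12S$.

## 4. Properties that hold for every choice of radii

**Lemma 4.** *Every covered vertex satisfies $d(v,f(v))\le39D(v)$. Hence every edge $uv$ satisfies $d_H(u,v)\le80D(u)$.*

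*Proof.* Let $\mathrm{ex}(v)=d(v,f(v))-D(v)$. We also maintain the invariant that $\mathrm{ex}(y)\le D(y)$ whenever a covered vertex $y$ has an uncovered child. Initially $\mathrm{ex}=0$.

If $v$ lies on a stem attached at $y$, then $\mathrm{ex}(v)\le\mathrm{ex}(y)\le D(y)\le D(v)$.

We claim that a vertex $v$ captured at level $a$ has $\mathrm{ex}(v)\le1.5a$. Its source $u$ lies on a stem or was captured at a level at most $a/2$. So $\mathrm{ex}(u)\le a$ by induction, and
$$\mathrm{ex}(v)\le\mathrm{ex}(u)+\rho(u,v)\le1.03a.$$
This proves the claim, and (3) gives $\mathrm{ex}(v)\le38D(v)$. By (2), every child of $v$ with $D\le2a$ is covered after this step. So if $v$ retains an uncovered child, then $D(v)>2a-\varepsilon\ge\mathrm{ex}(v)$, and the invariant holds.

Finally, if an edge $uv$ joins different cells, then $D(u)>1-\varepsilon$. Thus $d(f(u),f(v))\le78D(u)+40\varepsilon\le80D(u)$. ∎

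The next lemma says that the covered set spreads at least at constant speed.

**Lemma 5.** *Let $x,v\in U_i$. Suppose $x$ is covered by the end of pass $\tau$, or is a root awake in that pass. If*
$$\tau'=\tau-3000\,\big(d_i(x,v)+D(x)\big)>0,$$
*then $v$ is covered in a pass of index at least $\tau'$. In particular, all vertices with $D\le b_{i+1}$ are covered by the end of epoch $i$.*

*Proof.* We first make three observations about a pass of scale $S$.

(i) *Let $Q$ be a short path, uncovered at the start of the pass, on which $a/16<D\le a$. If some vertex of $Q$ is covered before level $a$, then all of $Q$ is covered after level $a$.* Indeed, each uncovered vertex of $Q$ is joined along $Q$ to a source, with $\rho\le2|Q|\le a/100$.

(ii) *If $y$ is covered in this pass by the end of level $2S$, then by that time every child $z$ of $y$ with $D(z)\le S$ is covered.* Let $a\le S$ be the level with $a/2<D(y)\le a$. If $y$ is covered before level $a$, then it is a source there, and $\rho(y,z)=0$ unless $z$ is already covered. Otherwise $y$ is captured at a level at least $a$, and (2) shows that $z$ is covered after that step.

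(iii) *Every active vertex is covered by the end of level $2S$.* If its stem was not chosen, then a short path $Q$, uncovered at the start of the pass, meets both its stem and a chosen stem. Apply (i) with the least power of two $a\ge\max_QD$, which is at most $2S$. Then apply (ii) repeatedly along the stem.

Now let $P$ be a short path in $G[U_i]$, and let $S$ be the least power of two with $S\ge\max_PD$. Then $S/4<D\le S$ on $P$. Suppose that at the start of a pass of scale $S$, some vertex of $P$ is covered or is an awake root. Each maximal uncovered subpath of $P$ then contains an active vertex. By (iii), and by (i) at level $4S$, all of $P$ is covered after the pass.

Passes of scale $S$ occur at intervals of $2S\le5D(P)$. Cut a shortest $x$–$v$ path of $G[U_i]$ as in (1), and apply the preceding paragraph to its short paths in order. The index decreases by at most $5\sum_jD(P_j)\le3000(d_i(x,v)+D(x))$.

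For the last assertion, each $v\in U_i$ with $D(v)\le b_{i+1}$ is within $d_i$-distance $b_{i+1}$ of a root. All roots are awake in pass $R_0=\Lambda b_{i+1}$, and $\Lambda>6000$. ∎

Labels, in turn, spread at most at constant speed.

**Lemma 6.** *Suppose $v$ receives a label $s$ of rank $j$ in pass $\tau$ of epoch $i$. Then $\tau\le R_j$, both $d_i(s,v)$ and $d_H(s,v)$ are at most $3000R_j$, and $s$ is not $j$-crowded.*

*Proof.* A vertex covered in a pass of scale $S$ has the same cell and label as some chosen active vertex. It is joined to that vertex by part of a stem and at most one path from (3) per level. Their $d_i$-distance is therefore at most $25S$.

Trace the label of $v$ back to the stem of $s$. This gives passes $R_j\ge\tau_1>\dots>\tau_n=\tau$ with scales $S_1,\dots,S_n$, where the relevant active vertex of each pass after the first has a neighbour covered in the preceding listed pass. Hence $S_{l+1}/4<12S_l+\varepsilon$, and so $S_{l+1}\le32S_l$.

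Both $\tau_l$ and $\tau_{l+1}$ are multiples of $\min(S_l,S_{l+1})$. Thus $S_{l+1}\le32(\tau_l-\tau_{l+1})$. Together with $S_1\le\tau_1$, this gives $\sum_lS_l\le33R_j$. Pass $\tau_l$ contributes at most $26S_l$ to $d_i(s,v)$ and, by Lemma 4, at most $80S_l$ to $d_H(s,v)$. Both distance bounds follow.

If $s$ were $j$-crowded, it would be within $d_i$-distance $2\cdot10^5R_j$ of a point of $X_{j+1}$. That point is awake in pass $\Lambda R_j$. By Lemma 5, $s$ would be covered before pass $R_j$, so it could not become a label. ∎

A step *threatens* a short path $P$ if $P$ is uncovered just before the step and one of the following holds:

- it is a planting step that covers a vertex of $P$;
- it is a growth step in which some source reaches a vertex of $P$.

**Lemma 7.** *There is an absolute constant $J$ with the following properties.*

*(a) If $P$ is a short path in $G[U_i]$, then at most $J/2$ steps of epoch $i$ threaten a subpath of $P$.*

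*(b) If distinct steps, in chronological order, threaten short paths $P_1\supseteq\dots\supseteq P_n$, then $n\le J$.*

*Proof.* (a) By (3), such a step belongs to a pass of scale $S>D(P)/12$. If it is a growth step, its level lies between $D(P)/3$ and $26D(P)$. So each pass has $O(1)$ such steps.

Let $\tau$ be the first pass containing one. This pass covers a vertex $x$ with $D(x)=O(D(P))$ that is within $d_i$-distance $O(D(P))$ of every vertex of $P$. By Lemma 5, all the passes in question have indices in an interval of length $O(D(P))$. These indices are multiples of the least power of two exceeding $D(P)/12$, so there are $O(1)$ of them.

(b) If the first step is in epoch $i$, then $D<13R_{K-1}<b_{i+2}$ on $P_1$. So $P_1$ is covered by the end of epoch $i+1$. In each of these two epochs, apply (a) to the first $P_l$ whose step lies in that epoch. ∎

## 5. Witnesses and the choice of radii

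Consider a growth step at level $a$, before its radii are chosen. A pair of labels $(s,s')$, possibly equal, is *requested* if there are sources $u,u'$ with these labels that reach the respective ends $v,v'$ of an uncovered short path.

For each requested pair, fix one such configuration. Its *witness* is the walk from $u$ to $u'$ formed by $P_{uv}$, the short path, and $P_{u'v'}$. By (3), it has length less than $5a$, and $a/25<D<3a$ on it.

Remove the two ends of the witness, shorten the remaining uncovered walk to a path, and cut that path as in (1). This creates $O(1)$ short paths, which we call *segments of level $a$*. A segment created in epoch $i$ has $D<b_{i+2}$ throughout, so it is covered by the end of epoch $i+1$.

**Lemma 8.** *Epoch $i$ creates $k^{O(1)}$ segments. For every $z\in U_i$ and every $a$, at most $e^{3h}$ of its level-$a$ segments come within $d_i$-distance $10^4a$ of $z$.*

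*Proof.* There are at most $h$ growth steps and $(2m)^2$ pairs of labels, which gives the first claim.

Consider a witness that produces one of the segments near $z$, and let $s$ be one of its labels, of rank $j$. By Lemma 6, its pass satisfies $a\le4S\le4\tau\le4R_j$. Hence
$$d_i(s,z)\le3000R_j+(10^4+5)a<5\cdot10^4R_j.$$
Labels of rank $j$ are not $j$-crowded, so there are at most $e^h$ such labels of each rank. The number of segments is therefore $O(hK^2e^{2h})\le e^{3h}$. ∎

**Lemma 9.** *The radii can be chosen so that the ends $x,y$ of every segment of level $a$ satisfy $d_H(x,y)=O(ha)$.*

*Proof.*

**Bookkeeping.** We partition the vertex sequence of each segment $Q$ into intervals called *parts*. A part is either *open*, in which case it is uncovered, or *closed*, in which case its two ends lie in the same cell. Initially $Q$ is one open part.

A *group* of a step is a chosen stem, or the set of vertices captured by one source. After the step, process its groups one at a time. If a group meets the open parts of $Q$, take its first and last vertices in those parts. Make the whole interval between them, inclusive, one closed part, and remove its vertices from all other parts.

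Each such group adds at most two parts. It adds at most one open part, and does so only by splitting an open part that it meets. After all groups are processed, the open parts are again uncovered.

The initial part has *generation* $0$. When a step threatens an open part of generation $g$, the open parts remaining inside it receive generation $g+1$, even if nothing was covered. By Lemma 7(b), generations are at most $J$.

We show that every segment always has $O(h)$ parts. Eventually all parts are closed, and Lemma 4, applied to the edges between consecutive parts, then proves the lemma. We argue by induction over the steps, so we may assume that every segment currently has at most $h^2$ parts.

**Random radii.** Consider a growth step at level $a$, after its segments have been created. Let $\beta=4000h/a$. Partition each threatened open part $P$ into at most $1+10\beta|P|$ subpaths, called *pieces*, each of length at most $0.1/\beta$.

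For every piece containing a reached vertex, select a source $u$ that minimizes $\min_v\rho(u,v)$, where $v$ ranges over the piece. Call the selected sources *special*. Give them independent mean-one exponential variables $E_u$, and set
$$r_u=\begin{cases}a/50-\beta^{-1}\ln E_u&\text{if $u$ is special},\\ a/100&\text{otherwise.}\end{cases}$$
We will enforce
$$e^{-20h}\le E_u\le e^{20h}.\tag{4}$$
Special radii then lie in $[3a/200,\,5a/200]$, so all radii are admissible.

Under (4), only special sources capture vertices of pieces. Indeed, by (2), the source selected for a piece beats every nonspecial source at each vertex of that piece, by at least $a/200-0.2/\beta>0$.

**Items.** In epoch $i$, create an item $w=(Q,g)$ for each segment $Q$ created so far in epochs $i-1$ and $i$, and each $0\le g\le J$. Its variables are the $E_u$ of the special sources that reach an open generation-$g$ part of $Q$.

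Let $N_w$ be the number of pieces in these parts, and pick a vertex $q_j$ in each piece. Let $M_w$ be the count in Lemma 2 for the variables of $w$, with $c_{uj}=e^{-\beta\rho(u,q_j)}$. Each $j$ has a positive entry, because a threatened part is connected, uncovered, and reached by a special source. Thus
$$Z_w=2^{M_w}3^{-N_w}\quad\text{satisfies}\quad\mathbb EZ_w\le1.$$
If $N_w=0$, set $M_w=0$ and $Z_w=1$.

Suppose $u$ captures a vertex of the $j$th piece. Applying (2) in both directions shows that its score at $q_j$ is within $0.2/\beta$ of the largest score there. Its score at $q_j$ equals $a/50-\beta^{-1}\ln(E_u/c_{uj})$, and $e^{0.2}<5/4$. Hence, under (4), **at most $M_w$ groups meet the open generation-$g$ parts of $Q$.**

Also create one item for each special source $u$, with the single variable $E_u$. Its function is $\frac12e^{20h}$ if (4) fails and $0$ otherwise, so its mean is at most $1$. Put $\Delta=\lceil e^{4h}\rceil$. Keeping this function at most $\Delta^4$ enforces (4).

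**Applying Lemma 3.** The rounds are the at most $h$ growth steps of epoch $i$. The old items are those whose segments were created in epoch $i-1$. There are $k^{O(1)}\le e^\Delta$ of them.

Join two old items in $\Gamma$ if the levels of their segments differ by a factor at most $75^2$ and the segments are within $d_{i-1}$-distance $1000$ times the smaller level. If an item of a level-$a'$ segment is adjacent to an item of $Q$, then $|Q|<100a'$. That segment therefore comes within $1100a'$ of any fixed vertex of $Q$. By Lemma 8, $\Gamma$ has maximum degree $O(e^{3h})<\Delta$.

We now check the two conditions in a round at level $a$. By (3), a segment reached by a source has its level in $(a/75,\,75a)$, and is within $d_i$-distance $2.1a$ of the source. Note also that $d_{i-1}\le d_i$ on $U_i$.

1. Let $w=(Q,g)$, and fix a vertex in each of its at most $h^2$ threatened parts. A segment reached by a source of $w$ comes within $d_i$-distance $6a$ of one of these vertices. By Lemma 8 there are $O(h^2e^{3h})$ such segments. Each has $O(h^2)$ pieces, and every source of $w$ was selected for one of those pieces. So $w$ overlaps $O(h^4e^{3h})\le\Delta$ items. Likewise, the item of a special source overlaps $O(e^{3h})$ items.

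2. Suppose two distinct old items overlap a common item. Their segments have levels in $(a/75,\,75a)$. They lie within $d_{i-1}$-distance $6a$ of the common item's source, or of its segment, which has length less than $a$. So they are within $13a$ of each other, and are adjacent in $\Gamma$.

We choose the radii by the strategy of Lemma 3.

**Counting parts.** Fix $w=(Q,g)$. Let $n_g$ be the number of open generation-$g$ parts of $Q$ created so far. These parts are disjoint, and each is threatened at most once while it has generation $g$. A threatening growth step has level $a>D(Q)/3$, and $|Q|\le D(Q)/200$. Summing over growth steps therefore gives
$$\sum N_w\le n_g+600h.$$

In the epoch that creates $Q$, we have $Z_w=1$ in all but at most $J$ steps, by Lemma 7(a). In the next epoch, $w$ is old. Lemma 3 thus gives
$$\sum\log_2Z_w\le4J\log_2\Delta+5h+10\log_2\Delta=O(h).$$
It follows that $\sum M_w\le2n_g+O(h)$.

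In a planting step, each open part meets at most one chosen stem. So the total number $\gamma_g$ of groups that have met open generation-$g$ parts of $Q$ satisfies
$$\gamma_g\le3n_g+O(h).$$
Also $n_0=1$ and $n_{g+1}\le n_g+\gamma_g$. Since $g\le J=O(1)$, all $n_g$ and $\gamma_g$ are $O(h)$. Hence $Q$ has at most $1+2\sum_g\gamma_g=O(h)$ parts. For large $k$ this is less than $h^2$, which completes the induction. ∎

## 6. Proof of Theorem 1

Choose the radii as in Lemma 9.

**Vertices covered in the same step.** Suppose a step covers vertices $v,v'$ of a short path $P$ that was uncovered before the step. We claim that
$$d_H(v,v')=O(h\,D(P)).\tag{5}$$
In a planting step, $P$ meets only one chosen stem, so $f(v)=f(v')$.

In a growth step at level $a$ of epoch $i$, the labels of $v$ and $v'$ form a requested pair. Let $u,u'$ be the ends of its witness. Since $u$ and $v$ have the same label, Lemma 6 gives
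$$d_H(v,u)\le6000R_{K-1}=6000\Lambda^{2K+1}b_i=O(ha).$$
The same bound holds for $d_H(u',v')$. The sources $u,u'$ are joined by two edges and $O(1)$ segments, so $d_H(u,u')=O(ha)$ by Lemmas 4 and 9. Finally $a=O(D(P))$ by (3). This proves (5).

**Short paths.** Let $P$ be a short path with $D(P)>1$. Take the first step that covers a vertex of $P$, and apply (5) to the first and last vertices of $P$ that it covers. What remains is an uncovered prefix and an uncovered suffix, either possibly empty. Each is attached by one edge, whose ends are at $d_H$-distance $O(D(P))$ by Lemma 4.

Recurse on the prefix and the suffix. By Lemma 7(b), the recursion has depth at most $J$. So the ends of $P$ are at $d_H$-distance $O(2^Jh\,D(P))=O(h\,D(P))$.

**Terminal pairs.** By splitting shortest paths at terminals, it suffices to treat terminals $t,t'$ joined by a shortest path with no internal terminal. Such a path consists of a prefix in the initial cell of $t$, a middle path $P$ with $D(P)>1$, and a suffix in the initial cell of $t'$. The two connecting edges contribute $O(1)$ by Lemma 4, and $d(t,t')\ge3$. Cutting $P$ as in (1) gives
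$$d_H(t,t')\le O(1)+O(h)\sum_jD(P_j)=O(h)\,d(t,t').$$
Since $h=O(\log k/\log\log k)$, the theorem follows. ∎

Together with [CCCZ26], this places the optimal distortion between $\Omega(\sqrt{\log k})$ and $O(\log k/\log\log k)$. Its exact order remains open.
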